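\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\newenvironment{proofof}[1]{\smallskip\noindent\textbf{Proof of #1.}\ }{\hfill$\square$\par\smallskip}

\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

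\begin{document}
\title{Finite-time blow-up and non-uniqueness for the 2D incompressible Euler equations with bounded vorticity and sublinear velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unforced 2D incompressible Euler equations with bounded vorticity and with velocity growing at spatial infinity. P.-L. Lions asked whether the Cauchy problem is well-posed when the growth is at most linear. We show that global regularity and uniqueness both fail, already for smooth flows with sublinear velocity and with vorticity tending to zero at infinity. First, we construct a smooth initial velocity of size $|x|\log\log|x|/\log|x|$ whose solution blows up in finite time at every point except the origin. This rate is optimal: at this rate the problem is locally well-posed in a suitable class, and below it solutions are global. Second, we construct smooth steady states which can start moving spontaneously, with any prescribed small strain at the origin. For data growing like $h(|x|)$, such non-uniqueness occurs exactly when $\int^\infty h(r)r^{-2}\dd r=\infty$. Both phenomena come from the transmission of strain along an infinite chain of annuli carrying vorticity.
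\end{abstract}

\section{Introduction}
This paper concerns the unforced incompressible Euler equations in $\RR^2$,
\begin{equation}\label{eqn:euler}
\begin{rcases}
\partial_t u+u\cdot\nabla u+\nabla p=0\\
\nabla\cdot u=0
\end{rcases}
\end{equation}
whose vorticity $\omega=\partial_1u_2-\partial_2u_1$ obeys
\begin{equation}\label{eqn:vort}
\partial_t\omega+\nabla\cdot(u\omega)=0 .
\end{equation}
For flows which decay at infinity, the theorems of Wolibner \cite{Wol} and Yudovich \cite{Yud} show that conservation of $\|\omega\|_{L^\infty}$ rules out both singularity formation and non-uniqueness. Lions \cite[p.~146]{Lions} asked whether decay can be dropped, that is, whether the problem is well-posed for $\omega\in L^\infty$ and $|u|\le C(1+|x|)$. Our starting point is the recent paper of Suleiman \cite{Sul}, which takes up this question for symmetric flows of variable density.

Without symmetry, the following is known. Benedetto, Marchioro and Pulvirenti \cite{BMP} allow growth $|x|^\beta$ with $\beta<1$ when the vorticity also lies in a suitable $L^p$ space. Serfati \cite{Ser} treats bounded velocity and bounded vorticity; see also \cite{Kel}. For merely bounded vorticity and $\beta<\frac12$, Cozzi and Kelliher \cite{CK} prove local well-posedness, and Cobb and Koch \cite{CoKo} prove global well-posedness. Chae and Wolf \cite{CW} give a local theory for a class of Lipschitz velocities with linear growth, under a condition on the pressure.

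\subsection{Linear growth, symmetry and parasitic solutions}
At exactly linear growth there is an obstruction which does not involve the vorticity. The field
\begin{equation}\label{eqn:parasitic}
u(t,x)=s(t)(x_1,-x_2)
\end{equation}
solves \eqref{eqn:euler} for every smooth function $s$. Such flows can leave the state of rest, or blow up, at will. They are driven by a harmonic term in the pressure.

One way to exclude them is symmetry. Elgindi and Jeong \cite{EJ} prove global well-posedness for bounded vorticities invariant under rotation by $2\pi/m$, $m\ge3$, in the class of solutions with the same symmetry. Suleiman \cite{Sul} extends this theory, locally in time, to the inhomogeneous equations.

Another way is to require $u=o(|x|)$. One may hope that this also restores the Yudovich theory. For example, Cozzi and Kelliher \cite{CK} propose extending \cite{EJ} to $2$-fold symmetric flows growing slightly less than linearly. We show that sublinearity is not enough.

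\begin{theorem}[informal statement]
Among smooth planar Euler flows with sublinear velocity and with vorticity tending to zero at infinity, there is one which blows up in finite time. There is also a steady one which has infinitely many different evolutions.
\end{theorem}

\subsection{Notational conventions and functional setting}
We identify $\RR^2$ with $\mathbb C$, so that $\bar x=(x_1,-x_2)$. We write $x^\perp=(-x_2,x_1)$, and $\omega_v$ for the vorticity of a field $v$. The disc of radius $R$ about the origin is $B_R$, and $D_j=B_{e^j}$. Fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and put $\chi_j(x)=\chi(e^{-j}x)$. Let
\[
\cA=\{b+S\bar x:\ b,S\in\mathbb C\}
\]
be the space of affine fields with zero divergence and zero curl. We denote by $\Pi_jv=b_j(v)+S_j(v)\bar x$ the orthogonal projection of $v$ onto $\cA$ in $L^2(\chi_j\dd x)$. Thus $b_j$ and $S_j$ are the mean velocity and the mean strain at scale $e^j$. We use the scale-invariant quantities
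\[
|v|_j=e^{-2j}\|v\|_{L^2(D_j)},\qquad
\mu_j(v)=e^{-j}\|v\|_{L^\infty(D_j)},\qquad
E_j(v)=e^{-2j}\|v-\Pi_jv\|_{L^2(\chi_j\dd x)}.
\]
Their elementary properties are collected in Appendix \ref{app}. For real $j\ge3$ we set
\[
\ve_j=\frac{\log j}{j},\qquad\text{and we define}\qquad \tau(v)=\limsup_{j\to\infty}\frac{E_j(v)}{\ve_j}.
\]
For $j<3$ we put $\ve_j=\ve_3$. Since $E_j\le C\mu_j$, we have $\tau(v)<\infty$ if $v=O(|x|\log\log|x|/\log|x|)$, and $\tau(v)=0$ if the same holds with $o$ in place of $O$. Finally, $V$ is the Volterra operator $Vf(t)=\int_0^tf$.

\begin{definition}
For $a>0$, let $\cY_a$ be the space of divergence-free fields with bounded vorticity which satisfy
\begin{equation}\label{def:Ya}
|v(x)|\le C(1+|x|)\log^{-a}(e+|x|).
\end{equation}
A \emph{solution} on $[0,T]$ is a continuous divergence-free field $u$ on $[0,T]\times\RR^2$ with $|u|\le C(1+|x|)$, whose vorticity is bounded and satisfies \eqref{eqn:vort} in the sense of distributions. It is
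\begin{itemize}
\item \emph{sublinear} if $\sup_t|u(t,x)|=o(|x|)$;
\item \emph{of class $\cY_a$} if \eqref{def:Ya} holds uniformly in $t$, and \emph{of class $\cY$} if this is so for some $a>0$;
\item \emph{centered} if $b_0(u(t))$ does not depend on $t$.
\end{itemize}
\end{definition}

Centering only fixes the frame of reference. Given a solution $u$ and an index $J$, solve
\begin{equation}\label{eqn:frame}
\dot\xi=b_J\big(u(t,\cdot+\xi)\big)-b_J(u_0),\qquad \xi(0)=0 .
\end{equation}
The right side is locally Lipschitz in $\xi$ and grows at most linearly. Then $u(t,x+\xi(t))-\dot\xi(t)$ is a solution with the same datum and the same growth, and its coefficient $b_J$ is constant.

\subsection{Problem formulation and main results}
A blow-up statement has meaning only in a class where solutions are unique, so we begin with such a class.

\begin{theorem}[Well-posedness]\label{thm:wp}
Let $0<a\le1$, and let $u_0\in\cY_a$ with $\tau(u_0)<\infty$.
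\begin{enumerate}[label=\normalfont(\roman*)]
\item On any interval $[0,T]$ there is at most one centered solution of class $\cY$ with datum $u_0$. It satisfies $\tau(u(t))\le2\tau(u_0)$.
\item Such a solution exists if $T\tau(u_0)<ca^2$, where $c>0$ is an absolute constant. In particular, it is global if $\tau(u_0)=0$.
\end{enumerate}
\end{theorem}

Our main result is that the local solution need not be global.

\begin{theorem}[Finite-time blow-up]\label{thm:blowup}
There is a smooth divergence-free field $u_0$, with vorticity odd in $x_1$ and in $x_2$, such that for $|x|\ge3$ and $l\ge0$
\[
|u_0(x)|\le C|x|\frac{\log\log|x|}{\log|x|},\qquad
|\nabla^l\omega_0(x)|\le C_l|x|^{-l}\frac{\log\log|x|}{\log|x|},
\]
and such that the solution of Theorem \ref{thm:wp} exists on $[0,T]$ for every $T<\frac12$ and has the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
\item The strain $s(t)=\partial_1u_1(t,0)$ is positive, and $\int_0^{1/2}s(t)\dd t=\infty$.
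\item For each $R$, the field $u(t,x)-s(t)\bar x$ is bounded on $[0,\frac12)\times B_R$. Consequently
\[
\int_0^{1/2}|u(t,x)|\dd t=\infty\qquad\text{for every }x\ne0 .
\]
\item For each $R$, the vorticity vanishes on $B_R$ when $t$ is close enough to $\frac12$.
\end{enumerate}
\end{theorem}

Thus all the vorticity is carried to infinity in finite time, by the strain that it generates. By Theorem \ref{thm:wp}(ii), this cannot happen if $u_0=o(|x|\log\log|x|/\log|x|)$. Multiplying $u_0$ by a constant shows that a lifespan of order $1/\tau(u_0)$ is also optimal.

Our last theorem decides when sublinearity alone implies uniqueness.

\begin{theorem}[Non-uniqueness]\label{thm:nonuniq}
Let $h:[1,\infty)\to(0,\infty)$ be nondecreasing, with $h(r)/r$ nonincreasing.
\begin{enumerate}[label=\normalfont(\roman*)]
\item Suppose $\int_1^\infty h(r)r^{-2}\dd r<\infty$. Then a datum with bounded vorticity and $|u_0(x)|\le Ch(1+|x|)$ has at most one centered sublinear solution.
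\item Suppose $\int_1^\infty h(r)r^{-2}\dd r=\infty$. Then there are a smooth, $4$-fold symmetric steady state $u_0$ with $|u_0(x)|\le Ch(1+|x|)$, an integer $m$ and $\delta>0$ with the following property. For every real $s\in C_c^\infty((0,1))$ with $\|s\|_{C^{2m}}\le\delta$, there is a centered sublinear solution on $[0,1]$ with datum $u_0$ and
\[
\nabla u(t,0)=\operatorname{diag}(s(t),-s(t)).
\]
Its vorticity tends to zero at infinity, and $|\nabla^l\omega|\le C_l(1+|x|)^{-l}$ for every $l$.
\item If $h(r)=r\log^{-a}(er)$ with $0<a<1$, the solutions in \textup{(ii)} can be taken of class $\cY_a$.
\end{enumerate}
\end{theorem}

\begin{remark}
The solutions in Theorems \ref{thm:blowup} and \ref{thm:nonuniq}(ii) are classical and smooth in $x$ (Remark \ref{rem:smooth}). They have infinite energy, as they must. The blow-up solution is unique in the class $\cY$, and we do not claim that it is unique among all sublinear solutions. Theorem \ref{thm:nonuniq} shows that Theorem \ref{thm:wp}(i) becomes false if ``of class $\cY$'' is replaced by ``sublinear'', or if the hypothesis $\tau(u_0)<\infty$ is dropped.
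\end{remark}

\begin{remark}
Both data lie in the scale-invariant H\"older spaces of \cite{EJ,Sul}, and with constant density both examples also solve the inhomogeneous equations. The datum of Theorem \ref{thm:blowup} is $2$-fold symmetric, just outside the range $m\ge3$. The datum of Theorem \ref{thm:nonuniq}(ii) is covered by the uniqueness theorems of \cite{EJ,Sul}. Hence those theorems need the symmetry of the solution, and not only of the datum, even for sublinear flows.
\end{remark}

The earlier examples of blow-up for \eqref{eqn:euler} known to us have linear growth, like \eqref{eqn:parasitic}, or unbounded vorticity \cite{CISY,EMS}. Elgindi and Jeong \cite{EJ} show that, without symmetry, different approximations of the vorticity $\mathbf 1_{\{x_2>0\}}$ can lead to different limits; there the growth is again linear. The recent non-uniqueness results \cite{Choi,Coi,HQSZ} concern unbounded vorticity. The closest to Theorem \ref{thm:nonuniq} is \cite{HQSZ}, which also starts from steady arrays of disjoint radial vortices with zero circulation.

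\subsubsection{The transmission of strain}
We explain the mechanism informally. Place vorticity of size $\lambda_j$ in an annulus of radius $e^j$; we call this the $j$-th ring. Let $s_j(t)$ be the strain inside it. The ring is deformed by the strain, and for a suitable profile it responds by generating an additional strain $\lambda_jVs_j$ in its interior. Thus $s_j-s_{j+1}\approx\lambda_jVs_j$. In terms of $\sigma_j=\sum_{i<j}\lambda_i$, this is the Klein--Gordon equation in null coordinates,
\[
\partial_t\partial_\sigma s=-s .
\]
Solved inward, it amplifies a strain by a factor of about $e^{2\sqrt{\sigma t}}$. If $\lambda_j=\ve_j$, this factor is about $j^{\sqrt{2t}}$. An initial strain of size $\ve_j$ at the $j$-th ring then has a divergent effect at the origin at time $\frac12$. Solved outward, the same equation is dispersive. A smooth signal $s(t)$ at the origin decays as $\sigma\to\infty$, so it is compatible with sublinear growth whenever $\sum\lambda_j=\infty$.

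Several of our tools are borrowed. Local energy estimates with a decomposed pressure come from Zelik \cite{Zel} and Cobb and Koch \cite{CoKo}, and the uniqueness proof builds on Yudovich's argument \cite{Yud}. Measuring a field modulo affine functions is the point of view of \cite{CW}. Reducing the Biot--Savart law of an odd flow to its leading strain goes back to Kiselev and \v{S}ver\'ak \cite{KS}; see also \cite{Elg}. Data made of one profile repeated at many scales appear in \cite{BL,EJ17}.

\subsection{Outline of the paper}
Section \ref{sec:wp} proves Theorem \ref{thm:wp} and Theorem \ref{thm:nonuniq}(i). Section \ref{sec:blowup} constructs the chain of rings and proves Theorem \ref{thm:blowup}. Section \ref{sec:nonuniq} proves the rest of Theorem \ref{thm:nonuniq}.

\section{Existence and uniqueness}\label{sec:wp}
In this section $C$ is an absolute constant unless we say otherwise.

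\subsection{The pressure}
\begin{lemma}\label{lem:pressure}
Let $v$ be continuous and divergence-free on $[0,T]\times\RR^2$, and let $F\in L^\infty_tH^1_{\rm loc}$ be a matrix field. Suppose that $|v|\le M(1+|x|)$, $|F|\le M(1+|x|)^2$, and that $\partial_tv+\dv F$ has zero curl. Then for each $j\ge0$ there is $q_j\in L^\infty_tH^1_{\rm loc}$ such that
\begin{gather}
v(t)-v(0)+\int_0^t(\dv F+\nabla q_j)\dd t'\in\cA, \label{eqn:pressure}\\
e^{-3j}\|q_j\|_{L^2(D_j)}\le C\sum_{k\ge j}e^{j-4k}\|F\|_{L^2(D_k)}. \label{ineq:pressure}
\end{gather}
Moreover, with $\tilde v=v-\Pi_jv$, the function $E_j(v)^2$ is Lipschitz in time and
\begin{equation}\label{ineq:energy}
\ddt E_j(v)^2\le-2e^{-4j}\int\chi_j\,\tilde v\cdot\dv F+C|\tilde v|_j\sum_{k\ge j}e^{j-4k}\|F\|_{L^2(D_k)} .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma=-\frac1{2\pi}\nabla^2\log|x|$, and let $P(x,y)$ be the second order Taylor polynomial of $x\mapsto\Gamma(x-y)$ at $x=0$. On $D_j$ define
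\[
q_j=(-\Delta)^{-1}\dv\dv(\mathbf 1_{D_{j+1}}F)+\int_{y\notin D_{j+1}}\big[\Gamma(x-y)-P(x,y)\big]:F(y)\dd y .
\]
The first operator is bounded on $L^2$, and the bracket is $O(|x|^3|y|^{-5})$. This gives \eqref{ineq:pressure}. For $k>j$, the difference $q_k-q_j$ is a harmonic polynomial of degree at most two. So $q_j$ extends to the plane as a solution of $-\Delta q_j=\dv\dv F$, and it belongs to $L^\infty_tH^1_{\rm loc}$ by interior regularity.

The field in \eqref{eqn:pressure} has zero divergence and zero curl, so it equals $\sum_{l\ge0}c_l\bar x^l$. Replacing $q_j$ by $q_k$ changes only $c_0$ and $c_1$. Make this replacement and test against $\chi_k(e^{-k}x)^l$. The growth assumptions and \eqref{ineq:pressure} give $|c_l|e^{(l+2)k}\le C(l,M,T)e^{3k}$. Letting $k\to\infty$, we get $c_l=0$ for $l\ge2$.

By \eqref{eqn:pressure}, $\partial_t\tilde v=-(I-\Pi_j)(\dv F+\nabla q_j)$. Pair this with $\chi_j\tilde v$, and use that $\tilde v$ is divergence-free and orthogonal to $\cA$. The pressure contributes $\int q_j\tilde v\cdot\nabla\chi_j$, and \eqref{ineq:energy} follows.
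\end{proof}

\begin{lemma}\label{lem:compact}
Let $u^n$ be solutions on $[0,T]$ with $|u^n|\le M(1+|x|)$ and $|\omega^n|\le M$. Suppose that the functions $t\mapsto\Pi_Ju^n(t)$ are equicontinuous for some $J$. Then a subsequence converges locally uniformly to a solution.
\end{lemma}
\begin{proof}
Let $k\ge J$. By Lemma \ref{lem:pressure} with $F=u^n\otimes u^n$, the fields $u^n-\Pi_ku^n$ are uniformly Lipschitz in time with values in $H^{-1}(D_k)$. Since $\Pi_ku^n=\Pi_Ju^n-\Pi_J(u^n-\Pi_ku^n)$, the $u^n$ are equicontinuous in time in the same space. They are bounded in $C^{1/2}_{\rm loc}$ by Lemma \ref{lem:calc}(iv). So the Arzel\`a--Ascoli theorem applies. Equation \eqref{eqn:vort} passes to the limit because the vorticities converge weakly-$*$.
\end{proof}

\subsection{\textit{A priori} estimates}
For divergence-free $v,w$ and a test function $\varphi$, put
\begin{equation}\label{def:B}
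\cB_\varphi(v,w)=\frac12\int(\omega_vw+\omega_wv)\cdot\nabla\varphi=-\frac12\int(v\otimes w+w\otimes v):\nabla\nabla^\perp\varphi .
\end{equation}
The two expressions agree because $v\cdot\nabla v=\frac12\nabla|v|^2+\omega_vv^\perp$. The first shows that $\cB_\varphi$ vanishes on $\cA\times\cA$, and the second that it is bounded on $L^2\times L^2$. For a solution, $\ddt\int\omega\varphi=\cB_\varphi(u,u)$.

\begin{proposition}\label{prop:apriori}
Let $u$ be a solution on $[0,T]$, and let $\bar\mu_j=\sup_t\sup_{k\ge j}\mu_k(u(t))$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item There is an absolute $\delta_0>0$ such that $T\bar\mu_j\le\delta_0$ implies $E_j(u(t))\le2\sup_{k\ge j}E_k(u_0)$.
\item With all quantities evaluated on $u(t)$,
\[
\Big|\ddt(S_j-S_{j+1})\Big|\le CE_{j+2}\big(E_{j+2}+|S_{j+2}|+e^{-j}|b_{j+2}|\big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $A=\Pi_ju$ and $\tilde u=u-A$. Since $\dv(A\otimes A)=\frac12\nabla|A|^2$, Lemma \ref{lem:pressure} applies with $F=u\otimes u-A\otimes A$. Here $\dv F=u\cdot\nabla\tilde u+\tilde u\cdot\nabla A$. After an integration by parts, the first term on the right of \eqref{ineq:energy} is at most $C\bar\mu_j|\tilde u|_j^2$. For $k\ge j$, Lemma \ref{lem:calc}(i),(ii) gives
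\[
e^{-3k}\|F\|_{L^2(D_k)}\le C\bar\mu_j|\tilde u|_k,\qquad |\tilde u|_k\le C(k-j+1)\sup_{i\ge j}E_i .
\]
Hence $\ddt E_j^2\le C\bar\mu_j\sup_{i\ge j}E_i^2$. Apply this at every scale $k\ge j$. The finite quantity $X=\sup_t\sup_{k\ge j}E_k^2$ then satisfies $X\le\sup_{k\ge j}E_k(u_0)^2+C\delta_0X$, which proves (i).

(ii) By Lemma \ref{lem:calc}(iii), the derivative equals $\cB_{\varphi_j}(u,u)$, where $\varphi_j$ is supported in $D_{j+1}$ and $|\nabla^2\varphi_j|\le Ce^{-4j}$. With $A=\Pi_{j+2}u$ this is $\cB_{\varphi_j}(u-A,u+A)$. Now use Lemma \ref{lem:calc}(i).
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{prop:uniq}
Let $u^1,u^2$ be centered sublinear solutions on $[0,T]$ with the same datum $u_0$. Suppose that $E_j(u_0)\le\lambda_j$ for a positive nonincreasing sequence $\lambda_j$, and that one of the following holds:
\begin{enumerate}[label=\normalfont(\alph*)]
\item $\sum\lambda_j<\infty$;
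\item $\lambda_j$ is a constant multiple of $\ve_j$, and both solutions are of class $\cY_a$ for some $0<a\le1$.
\end{enumerate}
Then $u^1=u^2$.
\end{proposition}
\begin{proof}
In this proof $C$ may depend on the solutions, but not on $j$ or on the exponent $p\ge4$. By Proposition \ref{prop:apriori}(i), $E_j(u^i(t))\le C\lambda_j$ for all $j$. Let $w=u^1-u^2$. For $j\ge1$, set $\nu_j=1$ in case (a) and $\nu_j=j^{-a/2}$ in case (b). Define the bounded nondecreasing function $Y$ and its integral $I$ by
\[
Y(t)=\sup_{t'\le t}\sup_{j\ge1}\frac{|w(t')|_j}{\nu_j},\qquad I(t)=p\int_0^tY^{1-2/p}\dd t' .
\]

\underline{Step 1: the part of $w$ orthogonal to $\cA$.} Use \eqref{ineq:energy} with $F=u^1\otimes u^1-u^2\otimes u^2$, so that $\dv F=u^1\cdot\nabla w+w\cdot\nabla u^2$. Write $w=\tilde w+\Pi_jw$ in the first term and integrate by parts. This term and the pressure term contribute at most $C\nu_j^2Y^2$. For the remaining term, H\"older's inequality and Lemma \ref{lem:calc}(iv) give
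\[
e^{-4j}\int_{D_j}|\tilde w||w||\nabla u^2|\le Cp\,|w|_j^{2-2/p}\mu_j(w)^{2/p}\le Cp\,\nu_j^2Y^{2-2/p},
\]
since $\mu_j(w)\le C\nu_j$. Hence $E_j(w)\le C\nu_j(YI)^{1/2}$. As $b_0(w)=0$, Lemma \ref{lem:calc}(ii) gives the same bound for $e^{-j}|b_j(w)|$.

\underline{Step 2: the strain.} We claim that
\begin{equation}\label{ineq:Sdiff}
|S_j(w(t))-S_{j+1}(w(t))|\le C\lambda_j\int_0^t|w|_{j+2}\dd t' .
\end{equation}
For any fixed finite range of $j$, this follows from $\ddt\int\omega_w\varphi_j=\cB_{\varphi_j}(w,u^1+u^2)$. For large $j$, put $A=\frac12\Pi_{j+3}(u^1+u^2)$, and let $\varphi$ solve $\partial_{t'}\varphi+A\cdot\nabla\varphi=0$ on $[0,t]$ with $\varphi(t)=\varphi_j$. The flow of $A$ is affine, and $T\mu_{j+2}(A)$ is small by sublinearity. So $\varphi$ is supported in $D_{j+2}$ and $|\nabla^2\varphi|\le Ce^{-4j}$. By \eqref{def:B}, $\int\omega_wA\cdot\nabla\varphi=\cB_\varphi(w,2A)$. Therefore
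\[
\Big|\frac{\mathrm d}{\mathrm dt'}\int\omega_w\varphi\Big|=|\cB_\varphi(w,u^1+u^2-2A)|\le C|w|_{j+2}\big(E_{j+3}(u^1)+E_{j+3}(u^2)\big),
\]
which proves \eqref{ineq:Sdiff}.

Next we have
\begin{equation}\label{ineq:sum}
\sum_{k\ge j}\lambda_k|w|_{k+2}\le Cp\,\nu_jY^{1-2/p}.
\end{equation}
This is clear in case (a). In case (b), combining $|w|_k\le Ck^{-a}$ with $|w|_k\le\nu_kY$ gives $|w|_k\le Ck^{-a/p}\nu_kY^{1-2/p}$. Then \eqref{ineq:sum} follows from $k^{-a/p}\log k\le p/a$ and $\sum_{k\ge j}\nu_k/k\le C\nu_j$. Since $S_j(w)\to0$ as $j\to\infty$, summing \eqref{ineq:Sdiff} gives $|S_j(w)|\le C\nu_jI$.

\underline{Step 3.} We have $|w|_j\le C(E_{j+1}(w)+e^{-j}|b_{j+1}(w)|+|S_{j+1}(w)|)$. So $Y\le C(YI)^{1/2}+CI$, and hence $Y\le CI$. Thus $I'\le CpI^{1-2/p}$, which gives $I(t)\le(2Ct)^{p/2}$. Letting $p\to\infty$, we find $w=0$ on $[0,1/(4C)]$. The constants are uniform on $[0,T]$, so we can repeat the argument.
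\end{proof}

Case (a), with $\lambda_j=Ch(e^j)e^{-j}$, proves Theorem \ref{thm:nonuniq}(i). Case (b) and Proposition \ref{prop:apriori}(i) prove Theorem \ref{thm:wp}(i).

\subsection{Existence}
\begin{proofof}{Theorem \ref{thm:wp}(ii)}
Replacing $a$ by $a/2$, we may assume $a\le\frac12$. Choose $\tau'>\tau(u_0)$ with $T\tau'<ca^2$. Choose $M\ge\tau'+\|\omega_0\|_{L^\infty}$ such that $\mu_j(u_0)\le Mj^{-a}$ for $j\ge1$. Let $J$ be large in terms of $u_0,T,\tau',M$ and $a$; in particular $E_j(u_0)\le\tau'\ve_j$ for $j\ge J$.

\underline{Step 1: approximation.} Let $\psi^n$ be the stream function of $u_0-\Pi_nu_0$ with mean zero on $D_{n-1}$. Let $\Psi^n$ be the stream function of $\Pi_nu_0$ vanishing at the origin. Fix a smooth function $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
\[
u_0^n=\nabla^\perp(\chi_{n-2}\psi^n)+\nabla^\perp\big(\zeta(n^{-1}\log|x|)\Psi^n\big).
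\]
This field has compact support and equals $u_0$ on $D_{n-3}$. By the Poincar\'e inequality, the first term has $L^2$ norm at most $Ce^{2n}E_n(u_0)$. The second term differs from $\zeta(j/n)\Pi_nu_0$ by at most $CMn^{-1-a}\min(1,e^{4n-2j})$ in the norm $|\cdot|_j$. Hence, for $n$ large and $j\ge J$,
\[
E_j(u_0^n)\le C\tau'\ve_j,\qquad \mu_j(u_0^n)\le CMj^{-a},\qquad \|\omega_0^n\|_{L^\infty}\le CM .
\]
Let $u^n$ be the Yudovich solution with this datum, in the frame \eqref{eqn:frame} in which $b_J$ is constant. It is bounded on $[0,T]\times\RR^2$.

\underline{Step 2: uniform bounds.} Put $\alpha(t)=\frac a2(1-\frac t{2T})\in[\frac a4,\frac a2]$. We claim that
\begin{equation}\label{ineq:boot-exist}
\mu_j(u^n(t))\le j^{-a/8},\qquad |S_j(u^n(t))|\le j^{-\alpha(t)}\qquad(j\ge J,\ t\le T).
\end{equation}
Both inequalities are strict at $t=0$. Since $u^n$ is bounded, they are automatic for all but finitely many $j$. So it suffices to assume them on $[0,T']$ and improve them there.

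Proposition \ref{prop:apriori}(i) gives $E_j\le C\tau'\ve_j$ for $j\ge J$. Lemma \ref{lem:calc}(ii) then gives $e^{-j}|b_j|\le CMj^{-a}$. We sum Proposition \ref{prop:apriori}(ii), using that $S_k\to0$ as $k\to\infty$. For $J$ large,
\begin{align*}
|S_j(t)|&\le CMj^{-a}+C\tau'\int_0^t\sum_{k\ge j}\ve_kk^{-\alpha(t')}\dd t'\\
&\le CMj^{-a}+\frac{C\tau'}a\int_0^tj^{-\alpha(t')}\log j\dd t'
\le CMj^{-a}+\frac{C\tau'T}{a^2}\,j^{-\alpha(t)} .
\end{align*}
This is at most $\frac12j^{-\alpha(t)}$ if $c$ is small and $J$ is large. Finally, Lemma \ref{lem:calc}(iv) gives
\[
\mu_j\le CM\ve_j^{1/2}+CMj^{-a}+Cj^{-a/4}\le\tfrac12j^{-a/8}.
\]
This proves \eqref{ineq:boot-exist}.

\underline{Step 3.} The sum in Step 2 also shows that $S_J(u^n(t))$ is Lipschitz in $t$, uniformly in $n$. Lemma \ref{lem:compact} gives a solution of class $\cY_{a/8}$ with datum $u_0$. We center it using \eqref{eqn:frame}. If $\tau(u_0)=0$, then $T$ is arbitrary, and the solutions for different $T$ agree by uniqueness.
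\end{proofof}

\begin{remark}\label{rem:smooth}
The velocity of any solution is locally log-Lipschitz and grows at most linearly. So its vorticity is transported by its flow \cite{DL}, and the flow is locally H\"older. If $u_0$ is smooth, alternating this fact with interior Schauder estimates shows that all spatial derivatives of $u$ are continuous in $(t,x)$. By \eqref{eqn:pressure}, a centered solution with smooth datum is classical as soon as $S_0(u(t))$ is $C^1$. For the solutions of Theorem \ref{thm:wp}, this follows by summing Proposition \ref{prop:apriori}(ii). For those of Theorem \ref{thm:nonuniq}(ii), we will have $S_0(u(t))=s(t)$.
\end{remark}

\section{Finite-time blow-up}\label{sec:blowup}
\subsection{The strain generated by a ring}
From now on all vorticities are odd in $x_1$ and in $x_2$. Let $\cK$ be the Biot--Savart operator, given by
\[
\overline{\cK\theta}(x)=\frac1{2\pi i}\int\frac{\theta(y)}{x-y}\dd y,
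\]
and put
\[
\kappa(y)=\frac{y_1y_2}{\pi|y|^4},\qquad Q(\theta)=\int\kappa\,\theta\dd y .
\]
Let $\theta$ be bounded with compact support. Then
\begin{equation}\label{ineq:K-inner}
\|\cK\theta\|_{L^\infty}\le C\|\theta\|_{L^\infty}|\supp\theta|^{1/2}.
\end{equation}
If $\theta$ vanishes on $B_{2|x|}$, we expand $(x-y)^{-1}$ in powers of $x$ and use the symmetry to get
\begin{equation}\label{ineq:K-outer}
|\cK\theta(x)-Q(\theta)\bar x|\le C|x|^3\int\frac{|\theta(y)|}{|y|^4}\dd y .
\end{equation}
Thus $Q(\theta)$ is the strain which $\theta$ generates at the origin. If $\vartheta$ is the polar angle of $y$, then
\begin{equation}\label{eqn:dkappa}
\bar y\cdot\nabla\kappa(y)=-\frac{\sin4\vartheta}{\pi|y|^2}.
\end{equation}

We shall approximate our solutions by flows with smooth compactly supported vorticity and velocity
\[
u=\cK\omega+\Big(s(t)+\int\kappa'\omega\Big)\bar x,
\]
where $s$ is smooth and $\kappa'$ is a bounded smooth function, odd in each variable. The added term has bounded gradient and no higher derivatives. So the classical proof of global existence, uniqueness and smoothness \cite[Chapters 3--4]{MB} applies without change. The symmetry is preserved, by uniqueness.

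\subsection{The initial data}
Let $\Omega^+\not\equiv0$ be smooth and odd in each variable. In the first quadrant, let it be nonnegative and supported in $\{1<|y|<2,\ y_2>y_1>\frac12\}$. Put $\Omega^-(y_1,y_2)=\Omega^+(y_2,y_1)$. For $\phi\in\RR$ write $y^\phi=(e^\phi y_1,e^{-\phi}y_2)$, and define
\[
g(\phi)=\int\Omega^+(y)\kappa(y^\phi)\dd y,\qquad
f(\phi)=g(\phi)-g(-\phi)=\int(\Omega^+-\Omega^-)(y)\kappa(y^\phi)\dd y .
\]
The function $g$ is positive and bounded. If $y_2>y_1>0$ and $\phi\ge0$, then $|y^\phi|\le|y^{-\phi}|$. Hence
\begin{equation}\label{ineq:fpos}
f(\phi)\ge0\qquad\text{for all }\phi\ge0 .
\end{equation}
By \eqref{eqn:dkappa}, $f'(0)>0$, and we normalize $\Omega^+$ so that $f'(0)=1$. Fix $\eta\in(0,1)$ and $C_2$ such that, for $0\le\phi\le\eta$,
\begin{equation}\label{ineq:fsmall}
|f(\phi)-\phi|\le C_2\phi^2,\qquad C_2\eta\le\tfrac12,\qquad g(\phi)\ge\tfrac12g(0).
\end{equation}
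The initial vorticity is
\begin{equation}\label{def:data}
\omega_0(x)=\sum_{j\ge j_0}\ve_j\Big[\Big(1+\frac\Lambda j\Big)\Omega^+-\Omega^-\Big](e^{-j}x).
\end{equation}
We will choose $\Lambda$ first, and then a large integer $j_0\ge\max(\Lambda,3)$. In this section $C$, $C_1$ and $c$ depend only on $\Omega^+$. We note that
\begin{equation}\label{ineq:eps}
\ve_j-\ve_{j+1}\le\frac{\ve_j}j,\qquad \ve_j\le\sum_{i\ge j}\frac{\ve_i}i\le3\ve_j .
\end{equation}

For $n\ge j_0$, keep only the rings $j\le n$ in \eqref{def:data}, and replace the others by the constant strain
\[
s_{n+1}=\Lambda g(0)\sum_{i>n}\frac{\ve_i}i .
\]
That is, let $\omega^n$ solve \eqref{eqn:vort} with $u^n=\cK\omega^n+s_{n+1}\bar x$. Let $\omega_j(t)$ be the part of $\omega^n(t)$ transported from the $j$-th ring. Suppressing $n$, we write
\[
Q_j(t)=Q(\omega_j(t)),\qquad s_j(t)=s_{n+1}+\sum_{j\le i\le n}Q_i(t).
\]
We extend $s_j$ to real $j\ge j_0$ by linear interpolation; it equals $s_{n+1}$ for $j\ge n+1$. The stretching $\phi_j$ of the $j$-th ring is defined by
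\begin{equation}\label{def:phi}
\dot\phi_j(t)=s_{j+\phi_j(t)}(t),\qquad\phi_j(0)=0 .
\end{equation}
The shifted index accounts for the outward motion of the ring.

\subsection{\textit{A priori} estimates}
The next proposition holds however large the stretching becomes.

\begin{proposition}\label{prop:rings}
There are constants $C_1$, $\Lambda$ and $j_0$, with $L:=5C_1$ and $\Lambda g(0)=4L+2$, such that the following holds for all $n\ge j_0$, all $t\in[0,1]$ and all integers $j_0\le j\le n$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $s_j\ge L\ve_j$, and $\phi_j$ is increasing.
\item $\supp\omega_j\subset\{|x|\ge\frac14e^{j+\phi_j}\}$, and $|Q_j|\le C\ve_j$.
\item $|u^n(t,x)-s_r(t)\bar x|\le C\ve_re^r$ for all real $r\ge j_0$ and $|x|\le4e^r$.
\item $\big|Q_j-\ve_j\big(f(\phi_j)+\Lambda g(\phi_j)/j\big)\big|\le C_1\ve_j^2t$. In particular, $Q_j\ge-C_1\ve_j^2$.
\item If $\phi_j(t)\le\eta$, then $|\phi_j-Vs_j|\le C_1\ve_jt$ and $Q_j\ge\frac14\ve_j\phi_j+(2L+1)\ve_j/j$.
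\end{enumerate}
\end{proposition}
\begin{proof}
We use a continuity argument. Assume that on $[0,T']$
\begin{equation}\label{ineq:boot-rings}
\supp\omega_j\subset\{|x|\ge e^j/8\},\qquad s_j\ge L\ve_j\qquad(j_0\le j\le n).
\end{equation}
These hold with room to spare at $t=0$, where $s_j=\Lambda g(0)\sum_{i\ge j}\ve_i/i$. They imply that each $\phi_j$ is increasing.

\underline{Step 1: the velocity.} We have $|\omega_j|\le C\ve_j$ and $|\supp\omega_j|\le Ce^{2j}$. Hence $|Q_j|\le C\ve_j$, and $r\mapsto s_r$ is Lipschitz on $[j,\infty)$ with constant $C\ve_j$. Let $|x|\le4e^r$. By \eqref{ineq:K-inner}, the rings $i\le r+5$ contribute at most $C\sum\ve_ie^i\le C\ve_re^r$ to $u^n(x)$. By \eqref{ineq:K-outer}, a ring $i>r+5$ contributes $Q_i\bar x+O(\ve_ie^{3r-2i})$. This proves (iii).

\underline{Step 2: the trajectories.} Let $e^jZ(t)$ be the trajectory which starts at $e^jy$, where $y\in\supp\Omega^\pm$, and write $\phi=\phi_j$. As long as $|Z|\le4e^\phi$, statement (iii) with $r=j+\phi$ gives
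\[
\dot Z=\dot\phi\,\bar Z+O(\ve_je^\phi).
\]
Since $\phi$ is increasing, it follows that
\[
|e^{-\phi}Z_1-y_1|\le C\ve_jt,\qquad |e^\phi Z_2-y_2|\le C\ve_jte^{2\phi},
\]
and so $|Z-y^\phi|\le C\ve_jte^\phi$. Now $\frac12e^\phi\le|y^\phi|\le2e^\phi$. For $j_0$ large we therefore have $\frac14e^\phi\le|Z|\le3e^\phi$ on all of $[0,T']$. This proves (ii) and improves the first half of \eqref{ineq:boot-rings}.

We also obtain $|\kappa(Z)-\kappa(y^\phi)|\le C\ve_jt$. The flow preserves area and $\kappa$ is homogeneous of degree $-2$, so (iv) follows; its last assertion uses \eqref{ineq:fpos}. The first inequality in (v) follows from \eqref{def:phi} and the Lipschitz bound on $s_r$. We now fix $C_1$ so that both estimates hold. It does not depend on $L$, $\Lambda$ or $j_0$.

If $\phi_j(t)\le\eta$, then $\phi_j\ge(L-C_1)\ve_jt=4C_1\ve_jt$. Together with (iv) and \eqref{ineq:fsmall}, this gives the second inequality in (v).

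\underline{Step 3: positivity of the strain.} Fix $t$ and $j$. If $\phi_i(t)\le\eta$ for all $j\le i\le n$, then (v) and \eqref{ineq:eps} give $s_j\ge2L\ve_j$.

Otherwise, let $i_*\le n$ be the largest index with $\phi_{i_*}>\eta$. By \eqref{def:phi},
\[
|\dot\phi_{i+1}-\dot\phi_i|\le C\ve_i(1+|\phi_{i+1}-\phi_i|),
\]
and hence $|\phi_{i+1}-\phi_i|\le C\ve_i$. Also $\phi_{n+1}=s_{n+1}t<\eta/2$ if $j_0$ is large. So there is a first index $i'\in(i_*,n+1]$ with $\phi_{i'}<\eta/2$, and for $j_0$ large we have $\sum_{i_*<i<i'}\ve_i\ge c\eta$. Use (v) for $i>i_*$ and (iv) for $i\le i_*$. Taking $j_0$ larger if necessary,
\[
s_j\ge\frac{c\eta^2}8-C_1\sum_{i\ge j_0}\ve_i^2\ge2L\ve_j .
\]
This improves the second half of \eqref{ineq:boot-rings}.
\end{proof}

We may assume that $C_1\sum_{i\ge j_0}\ve_i^2\le1$. Next we bound the strain from above, up to time $\frac12$.

\begin{proposition}\label{prop:upper}
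For each $T<\frac12$ there are $a>0$ and $C_T$, independent of $n$, such that $s_j(t)\le C_Tj^{-a}$ for $t\le T$ and $j_0\le j\le n+1$.
\end{proposition}
\begin{proof}
Choose $\alpha_0<1<\beta$ so that $\alpha(t)=(\alpha_0^2-2\beta t)^{1/2}$ is positive on $[0,T]$. Let $J$ be large in terms of $\alpha_0,\beta,T$ and $\Lambda$. We claim that $s_j(t)<j^{-\alpha(t)}$ for all integers $J\le j\le n+1$. This holds at $t=0$. Suppose that it holds before time $t$.

By \eqref{def:phi}, $\phi_j(t)\le\int_0^tj^{-\alpha}\dd t'\le J^{-\alpha(T)}$. Hence $f(\phi_j)\le\beta^{1/2}\phi_j$ for $J$ large. Moreover, uniformly on $[0,T]$ and for $J$ large,
\[
\beta^{1/2}\sum_{i\ge j}\ve_ii^{-\alpha}\le\frac\beta\alpha\,j^{-\alpha}\log j=\ddt\, j^{-\alpha(t)} .
\]
Proposition \ref{prop:rings}(iv) now gives
\[
s_j(t)\le C(1+\Lambda)\sum_{i\ge j}\ve_i^2+j^{-\alpha(t)}-j^{-\alpha_0}<j^{-\alpha(t)},
\]
because $\sum_{i\ge j}\ve_i^2\le Cj^{-1}\log^2j$ and $\alpha_0<1$. This proves the claim. For $j<J$ we use $|Q_j|\le C\ve_j$.
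\end{proof}

\subsection{Proof of Theorem \ref{thm:blowup}}
\underline{Step 1: passage to the limit.} Fix $T<\frac12$. By Propositions \ref{prop:rings}(iii) and \ref{prop:upper}, we have $|u^n|\le C_T(1+|x|)$ on $[0,T]$, and \eqref{def:Ya} holds for $|x|\le e^n$ with constants independent of $n$. Each ring stays in a compact set away from the origin. So each $Q_j$ and $\phi_j$ is Lipschitz in $t$, uniformly in $n$. The tails $s_J$ are uniformly small, and therefore each $s_j$ is equicontinuous. The field $u^n$ is odd, and it is curl-free in $D_0$. Hence $\Pi_0u^n=s_{j_0}\bar x$.

By Lemma \ref{lem:compact} and a diagonal argument, a subsequence of $(u^n,Q_j,s_j,\phi_j)$ converges locally uniformly for $t<\frac12$. The limit $u$ is a centered solution of class $\cY$ on each $[0,T]$. Its initial vorticity is \eqref{def:data}. The bound on $u_0$ in the theorem follows from Proposition \ref{prop:rings}(iii), since $s_r(0)\le C\Lambda\ve_r$. So $u$ is the solution of Theorem \ref{thm:wp}.

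Equation \eqref{def:phi} and the inequalities of Proposition \ref{prop:rings} hold in the limit, for all $j\ge j_0$. Furthermore,
\[
s_j-s_{j+1}=Q_j,\qquad s_{j_0}=\partial_1u_1(t,0)=s(t),\qquad 0<s_r\le s+1,
\]
and $s_r(t)\to0$ as $r\to\infty$ for each $t<\frac12$. Part (ii) of the theorem follows from part (i) and Proposition \ref{prop:rings}(ii),(iii).

\underline{Step 2: reduction to a linear inequality.} Suppose, for a contradiction, that $\int_0^{1/2}s\dd t<\infty$. By dominated convergence,
\[
\sup_{t<1/2}\phi_j(t)\le\int_0^{1/2}\sup_{r\ge j}s_r\dd t\to0\qquad\text{as }j\to\infty .
\]
Fix $J$ such that $\phi_j\le\eta$ on $[0,\frac12)$ for all $j\ge J$. Below, $C'$ and $c'$ may depend on $J$ and on $\int s$. By Proposition \ref{prop:rings}(v), the increasing function $\sum_{j\ge J}\ve_j\phi_j(t)$ is at most $4s_J(t)$. Let $\ell$ be large and put $t_1=\frac12-\frac1\ell$. Integrating over $[t_1,\frac12)$, we get
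\begin{equation}\label{ineq:loss}
\sum_{j\ge J}\ve_j\phi_j(t_1)\le C'\ell .
\end{equation}
Define
\[
\tilde\ve_j=\ve_j\big(1-C_2\phi_j(t_1)\big)\in[\ve_j/2,\ve_j],\qquad \tilde s_j=s_j-3C_1\ve_j\ge0 .
\]
For $t\le t_1$ and $j\ge J$, \eqref{ineq:fsmall} and Proposition \ref{prop:rings}(iv),(v) give
\[
Q_j\ge\tilde\ve_j(Vs_j-C_1\ve_jt)-C_1\ve_j^2t+(2L+1)\frac{\ve_j}j
\ge\tilde\ve_jV\tilde s_j+(2L+1)\frac{\ve_j}j .
\]
In view of \eqref{ineq:eps}, we conclude that
\begin{equation}\label{ineq:linear}
(I-\tilde\ve_jV)\tilde s_j\ge\tilde s_{j+1}+\frac{\ve_j}j\qquad\text{on }[0,t_1].
\end{equation}

\underline{Step 3: amplification.} The operator $(I-\ve V)^{-1}=\sum_l\ve^lV^l$ preserves positivity, and it dominates $e^{\ve V}$ on nonnegative functions. Also
\[
(e^{\sigma V}1)(t)=\sum_{l\ge0}\frac{(\sigma t)^l}{(l!)^2}=I_0(2\sqrt{\sigma t}),
\]
where the Bessel function $I_0$ is increasing and satisfies $I_0(z)\ge ce^zz^{-1/2}$ for $z\ge1$. Iterating \eqref{ineq:linear}, we obtain
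\[
s_J(t_1)\ge\sum_{k\ge J}\frac{\log k}{k^2}\,I_0\big(2\sqrt{\tilde\sigma_kt_1}\big),\qquad \tilde\sigma_k=\sum_{j=J}^k\tilde\ve_j .
\]
By \eqref{ineq:loss}, $\tilde\sigma_k\ge\frac12\log^2k-C'\ell$. For $\ell\le\log k\le2\ell$ it follows that $2\sqrt{\tilde\sigma_kt_1}\ge\log k-C'$. Keeping only these $k$,
\[
s_J(t_1)\ge c'\ell^{1/2}\sum_{\ell\le\log k\le2\ell}\frac1k\ge c'\ell^{3/2}=c'\big(\tfrac12-t_1\big)^{-3/2}.
\]
This holds for all $t_1$ close to $\frac12$. Since $s_J\le s+1$, it contradicts the integrability of $s$. Part (i) is proved.

\underline{Step 4: escape of the vorticity.} If some $\phi_j$ were bounded on $[0,\frac12)$, then $\dot\phi_j-s$ would be bounded, by \eqref{def:phi} and $|Q_i|\le C\ve_i$. This contradicts part (i). So $\phi_j(t)\to\infty$ as $t\to\frac12$, for every $j$. By Proposition \ref{prop:rings}(ii), only finitely many rings ever meet $B_R$, and each of them leaves it. This proves part (iii). \hfill$\square$

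\section{Non-uniqueness}\label{sec:nonuniq}
\subsection{The steady state}
Let $\psi\ge0$ be a nonzero smooth radial function supported in $B_{1/4}$. Put
\[
\Psi(y)=\sum_{k=0}^7(-1)^k\psi(y-c_k),\qquad c_k=\tfrac32e^{i\pi(2k+1)/8},\qquad U=\nabla^\perp\Psi,\qquad\Omega=\Delta\Psi .
\]
The eight vortices have disjoint supports, so $U\cdot\nabla\Omega=0$. The function $\Omega$ is $4$-fold symmetric and odd in each variable. We have $\cK\Omega=U$, and hence $Q(\Omega)=0$. By \eqref{eqn:dkappa}, an integration by parts, and the mean value property of the harmonic function $|y|^{-4}\sin4\vartheta$,
\begin{equation}\label{eqn:response}
\int\Omega\,\bar y\cdot\nabla\kappa=\frac{12}\pi\int\Psi\,\frac{\sin4\vartheta}{|y|^4}=\frac{96}\pi\Big(\frac23\Big)^4\int\psi .
\end{equation}
We normalize $\psi$ so that this equals $1$.

For Theorem \ref{thm:nonuniq}(ii), take $\lambda_j=\min\{h(e^j)e^{-j},1/j\}$ and $m=4$. For part (iii), take $\lambda_j=j^{-b}$ with $b=\max(a,\frac34)$, and take $m\ge4$ with $(1-b)m\ge2b$. In both cases
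\begin{equation}\label{ineq:lambda}
\lambda_{j+1}\le\lambda_j\le\min(1,e\lambda_{j+1}),\qquad\sum\lambda_j^2<\infty,\qquad\sum\lambda_j=\infty .
\end{equation}
In the first case the divergence follows from Cauchy's condensation test. The datum is
\[
u_0(x)=\sum_{j\ge j_0}\lambda_je^jU(e^{-j}x),
\]
where $j_0$ will be large. It is a smooth steady state, and $|u_0(x)|\le Ch(1+|x|)$. We set
\[
\sigma_j=1+\sum_{j_0\le i<j}\lambda_i .
\]

\subsection{The linear problem}
Let $T'\le1$. For smooth functions on $[0,T']$ which vanish near $t=0$, define
\[
\|f\|_l=\|e^{-t}\partial_t^lf\|_{L^2(0,T')} .
\]
For $l\ge1$ we have $\|Vf\|_l=\|f\|_{l-1}\le\|f\|_l$ and $\|\partial_t^{l-1}f\|_{L^\infty}\le C\|f\|_l$, with $C$ independent of $T'$.

\begin{lemma}\label{lem:decay}
Let $P_{i,k}=\prod_{i\le j<k}(I-\lambda_jV)$. Then
\[
\|P_{i,k}f\|_l\le\|f\|_l,\qquad \|P_{i,k}f\|_m\le C_m(1+\sigma_k-\sigma_i)^{-m/2}\|f\|_{2m}.
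\]
\end{lemma}
\begin{proof}
On these functions $V$ commutes with $\partial_t$, and $\partial_t^mP_{i,k}f=P_{i,k}V^m\partial_t^{2m}f$. So it suffices to bound $P_{i,k}$ and $P_{i,k}V^m$ on $L^2(e^{-2t}\dd t)$. These operators are causal, so we may extend functions by zero to the whole line. After conjugation by $e^{-t}$, the operator $V$ is the Fourier multiplier $(1+i\xi)^{-1}$. For $0\le\lambda\le1$,
\[
\Big|1-\frac\lambda{1+i\xi}\Big|^2=1-\frac{2\lambda-\lambda^2}{1+\xi^2}\le\exp\Big(-\frac\lambda{1+\xi^2}\Big).
\]
Both estimates follow, since $z^me^{-\sigma z}\le C_m(1+\sigma)^{-m}$ for $0\le z\le1$.
\end{proof}

\subsection{The truncated problem}
Let $s$ be as in the theorem. Keep only the rings $j_0\le j\le n$ of the datum, and solve \eqref{eqn:vort} with
\begin{equation}\label{eqn:gauge}
u=\cK\omega+\big(s(t)-Q(\omega)\big)\bar x .
\end{equation}
Here we cut off $\kappa$ radially inside $B_1$, which changes nothing while the vorticity stays outside $B_1$. The solution is smooth, and it is steady for small $t$.

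Let $\mathbb A=\{1\le|y|\le2\}$ and $\mathbb A'=\{\frac9{10}\le|y|\le\frac52\}$. As long as $\supp\omega\subset\bigcup_je^j\mathbb A$, we can write
\[
\omega(t,x)=\sum_j\lambda_j(\Omega+\theta_j)(t,e^{-j}x),\qquad\supp\theta_j\subset\mathbb A .
\]
Define $s_{j_0}=s$ and $s_{j+1}=s_j-\lambda_jQ(\theta_j)$. By \eqref{eqn:gauge}, the rescaled velocity $u_j(t,y)=e^{-j}u(t,e^jy)$ is given on $\mathbb A'$ by
\[
u_j=\lambda_jU+w_j,\qquad w_j=s_j\bar y+\lambda_jG_j,
\]
where
\begin{equation}\label{def:G}
\lambda_jG_j=\sum_{i<j}\lambda_ie^{i-j}\cK\theta_i(e^{j-i}y)+\sum_{i\ge j}\lambda_i\big[e^{i-j}\cK\theta_i(e^{j-i}y)-Q(\theta_i)\bar y\big].
\end{equation}
For $i\ne j$, the $i$-th term is antiholomorphic near $\mathbb A'$. It has size at most $C\lambda_ie^{-2|i-j|}\|\theta_i\|_{L^2}$, by the decay of the kernel when $i<j$ and by \eqref{ineq:K-outer} when $i>j$. With \eqref{ineq:lambda}, this gives
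\begin{equation}\label{ineq:G}
\|G_j\|_{H^{N+1}(\mathbb A')}\le C_N\Big(\|\theta_j\|_{H^N}+\sum_ie^{-|i-j|}\|\theta_i\|_{L^2}\Big).
\end{equation}
The same bound holds for time derivatives, since $G_j$ is linear in the $\theta_i$.

The vorticity equation reads
\begin{equation}\label{eqn:theta}
\partial_t\theta_j+u_j\cdot\nabla\theta_j=-w_j\cdot\nabla\Omega .
\end{equation}
Test it against $\kappa$ and use \eqref{eqn:response}. We get $\ddt Q(\theta_j)=s_j+R_j$, where
\begin{equation}\label{def:R}
R_j=s_j\int\theta_j\,\bar y\cdot\nabla\kappa+\lambda_j\int\big[(\Omega+\theta_j)G_j+\theta_jU\big]\cdot\nabla\kappa .
\end{equation}
Hence $s_{j+1}=(I-\lambda_jV)s_j-\lambda_jVR_j$, and therefore
\begin{equation}\label{eqn:duhamel}
s_k=P_{j_0,k}\,s-\sum_{j_0\le j<k}\lambda_jP_{j+1,k}VR_j .
\end{equation}

We write $[\theta]_{l,N}=\max_{l'\le l}\sup_{t\le T'}\|\partial_t^{l'}\theta\|_{H^N}$. Constants below may depend on $m$ and $\psi$, but not on $n$, $j_0$, $\delta$ or $T'$.

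\begin{proposition}\label{prop:chain}
There are $M$, $j_0$ and $\delta$, with $M\delta\le1$, such that the following holds with $T'=1$ whenever $\|s\|_{C^{2m}}\le\delta$ and $n\ge j_0$. The vorticity is supported in $\bigcup_je^j\mathbb A$, and for all $j$
\begin{equation}\label{ineq:boot-chain}
[\theta_j]_{2m,3}\le1,\qquad\|s_j\|_{2m}\le M\delta,\qquad\|s_j\|_m\le M\delta\,\sigma_j^{-m/2}.
\end{equation}
Moreover, $[\theta_j]_{0,N}\le C_N$ for every $N$.
\end{proposition}
\begin{proof}
The quantities in \eqref{ineq:boot-chain} are continuous in $T'$ and vanish for small $T'$. We assume \eqref{ineq:boot-chain} and the support condition on $[0,T']$, and we improve them.

\underline{Step 1: the vorticity.} Let $\Theta_{j,l}=\sum_ie^{-|i-j|}[\theta_i]_{l,3}$. We claim that
\begin{equation}\label{ineq:theta}
[\theta_j]_{l,N}\le C_N\big(\|s_j\|_l+\lambda_j\Theta_{j,l}\big)\qquad(0\le l\le2m,\ N\ge3).
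\end{equation}
The usual commutator estimate for \eqref{eqn:theta}, with the norms of $u_j$ and $w_j$ taken on $\mathbb A'$, gives
\[
\ddt\|\theta_j\|_{H^N}\le C_N\big(\|\nabla u_j\|_{L^\infty}\|\theta_j\|_{H^N}+\|u_j\|_{H^N}\|\nabla\theta_j\|_{L^\infty}+\|w_j\|_{H^N}\big).
\]
By \eqref{ineq:G} and \eqref{ineq:boot-chain}, we have
\[
\|\nabla u_j\|_{L^\infty}\le C,\qquad \|u_j\|_{H^N}\le C_N(1+\|\theta_j\|_{H^N}),\qquad \|\nabla\theta_j\|_{L^\infty}\le C\min(1,\|\theta_j\|_{H^N}).
\]
So the right side is at most $C_N(\|\theta_j\|_{H^N}+|s_j|+\lambda_j\Theta_{j,0})$, and Gr\"onwall's inequality proves \eqref{ineq:theta} for $l=0$.

Suppose that \eqref{ineq:theta} holds for $l-1$ and every $N$. Then \eqref{ineq:G} and \eqref{ineq:boot-chain} give
\[
[u_j]_{l-1,N}\le C_N,\qquad [w_j]_{l-1,N}\le C_N(\|s_j\|_l+\lambda_j\Theta_{j,l}).
\]
Apply $\partial_t^{l-1}$ to \eqref{eqn:theta} and use that $H^N$ is an algebra. This proves \eqref{ineq:theta} for $l$.

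Since $\sigma_j/\sigma_i\le1+|i-j|$, we have $\sum_ie^{-|i-j|}\sigma_i^{-m/2}\le C\sigma_j^{-m/2}$. Take the maximum over $j$ in \eqref{ineq:theta}, first with $l=2m$, and then with $l=m$ and the weight $\sigma_j^{m/2}$. If $\lambda_{j_0}$ is small, the last term is absorbed, and we find
\begin{equation}\label{ineq:theta2}
[\theta_j]_{2m,3}\le CM\delta,\qquad[\theta_j]_{m,3}\le CM\delta\,\sigma_j^{-m/2}.
\end{equation}
For $M\delta$ small this improves the first bound in \eqref{ineq:boot-chain}. Also $|u_j|\le C(\lambda_{j_0}+M\delta)\le\frac18$ on $\mathbb A'$. As $\Omega$ is supported in $\{\frac54\le|y|\le\frac74\}$, this improves the support condition.

\underline{Step 2: the remainder.} Differentiate \eqref{def:R} at most $2m-1$ times. In each product of $s_j$ and $\theta_j$, one factor carries at most $m$ derivatives. With $d_j=\lambda_j+M\delta\sigma_j^{-m/2}$, the bounds \eqref{ineq:G}, \eqref{ineq:boot-chain} and \eqref{ineq:theta2} therefore give
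\[
\|VR_j\|_{2m}\le Cd_jM\delta,\qquad\|VR_j\|_m\le Cd_jM\delta\,\sigma_j^{-m/2}.
\]
Since $m\ge4$ and $\sum\lambda_j\sigma_j^{-2}\le2$, we have
\[
d:=\sum_j\lambda_jd_j\le\sum_{j\ge j_0}\lambda_j^2+2M\delta .
\]

\underline{Step 3: the strain.} Apply Lemma \ref{lem:decay} to \eqref{eqn:duhamel}. Its first inequality gives
\[
\|s_k\|_{2m}\le C_0\delta(1+dM).
\]
For the lower norm, use its second inequality on the first term and on the terms with $\sigma_{j+1}\le\sigma_k/2$. For the other terms $\sigma_j\ge\sigma_k/4$, and we use its first inequality. This gives
\[
\|s_k\|_m\le C_0\delta(1+dM)\,\sigma_k^{-m/2}.
\]
Here $C_0$ does not depend on $M$. Take $M=4C_0$, and then take $j_0$ large and $\delta$ small so that $dM\le1$. The last two bounds in \eqref{ineq:boot-chain} are then improved by a factor $\frac12$. The final assertion of the proposition follows from \eqref{ineq:theta}.
\end{proof}

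\begin{proofof}{Theorem \ref{thm:nonuniq}(ii),(iii)}
Let $u^n$ be the truncated solution. The decomposition used in \eqref{def:G}, together with \eqref{ineq:boot-chain}, gives $|u^n|\le C|x|$ everywhere. It also gives
\begin{equation}\label{ineq:final}
|u^n(t,x)|\le C\big(|s_j(t)|+\lambda_j\big)|x|\le C\big(\sigma_j^{-m/2}+\lambda_j\big)|x|
\end{equation}
for $e^{j-1}\le|x|\le e^j$ and $j_0\le j\le n$. The field $u^n$ is odd, and it is curl-free in $D_0$. By \eqref{eqn:gauge} and \eqref{ineq:K-outer}, we have $\Pi_0u^n=s(t)\bar x$.

Lemma \ref{lem:compact} gives a limiting centered solution $u$ with datum $u_0$ and $\nabla u(t,0)=\operatorname{diag}(s(t),-s(t))$. It satisfies \eqref{ineq:final} for all $j\ge j_0$. Since $\sigma_j\to\infty$, it is sublinear. The bounds on its vorticity follow from $[\theta_j]_{0,N}\le C_N$.

In the setting of (iii), $\sigma_j$ is comparable to $j^{1-b}$ for large $j$. By the choice of $m$, the right side of \eqref{ineq:final} is then $O(j^{-b}|x|)$. So $u$ is of class $\cY_b$, and hence of class $\cY_a$.
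\end{proofof}

\appendix
\section{Some inequalities for the projections $\Pi_j$}\label{app}
\begin{lemma}\label{lem:calc}
Let $v$ be divergence-free with bounded vorticity $\omega$, and let $j\ge0$. All quantities without an argument are evaluated on $v$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item For $A=b+S\bar x$, both $|A|_j$ and $\mu_j(A)$ are comparable to $e^{-j}|b|+|S|$. Moreover,
\[
E_j+\mu_j(\Pi_jv)\le C|v|_j\le C\mu_j(v),\qquad |v-\Pi_{j+1}v|_j\le CE_{j+1}.
\]
If $\omega=0$ in $D_j$, then $\Pi_jv$ is the first order Taylor polynomial of $v$ at the origin.
\item $e^{-j}|b_{j+1}-b_j|+|S_{j+1}-S_j|\le CE_{j+1}$, and $|v-\Pi_jv|_k\le C\sum_{i=j+1}^{k+1}E_i$ for $k\ge j$.
\item There is a fixed $\varphi\in C_c^\infty(D_1;\mathbb C)$ such that $S_j-S_{j+1}=\int\omega\varphi_j$, where $\varphi_j=e^{-2j}\varphi(e^{-j}\cdot)$.
\item For $p\ge2$,
\begin{gather*}
\mu_j(v-\Pi_{j+2}v)\le CE_{j+2}+C(E_{j+2}\|\omega\|_{L^\infty})^{1/2},\\
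e^{-2j/p}\|\nabla v\|_{L^p(D_j)}\le C\big(p\|\omega\|_{L^\infty}+\mu_{j+1}(v)\big).
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling we may take $j=0$. Explicitly,
\[
b_0=\frac{\int\chi v}{\int\chi},\qquad S_0=\frac{\int\chi\,xv}{\int\chi|x|^2},
\]
where $xv$ is a product of complex numbers. Part (i) follows from these formulas and from $\chi_1=1$ on $D_0$. For its last assertion, expand $v$ in powers of $\bar x$.

For (ii), note that $\Pi_{j+1}v-\Pi_jv=-\Pi_j(v-\Pi_{j+1}v)$. This gives the first bound, and the second follows by telescoping.

For (iii), write $S_0-S_1=\int\rho(|x|^2)\,xv$. The function $\rho$ is smooth, has compact support, is constant near $0$, and satisfies $\int_0^\infty r\rho(r)\dd r=0$. Hence
\[
\varphi(x)=\frac1{2i\bar x^2}\int_0^{|x|^2}r\rho(r)\dd r
\]
belongs to $C_c^\infty(D_1)$. With $\partial=\frac12(\partial_1-i\partial_2)$, we have $2i\partial\varphi=\rho(|x|^2)x$ and $\omega=-2i\partial v$. An integration by parts proves (iii).

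For (iv), the Cauchy--Pompeiu formula shows that a divergence-free field differs at $x$ from its mean over the disc of radius $r$ about $x$ by at most $Cr\|\omega\|_{L^\infty}$. So for $x\in D_0$ and $0<r\le1$,
\[
|(v-\Pi_2v)(x)|\le Cr^{-1}E_2+Cr\|\omega\|_{L^\infty},
\]
and we optimize in $r$. For the gradient bound, write $v=\cK(\mathbf 1_{D_1}\omega)+v'$, where $v'$ is harmonic in $D_1$. Apply the Calder\'on--Zygmund inequality, whose constant is $O(p)$, to the first term, and interior estimates to the second.
\end{proof}

\end{document}
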